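\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}\newtheorem{Def}{Definition}
\theoremstyle{plain}\newtheorem{Th}{Theorem}
\theoremstyle{remark}\newtheorem{Fact}{Fact}
\theoremstyle{plain}\newtheorem{Le}{Lemma}

\newcommand{\ind}{\mathbf{1}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rank}

\title[Carleson--Hunt theorem over nested rectangles]{Carleson--Hunt theorem over nested rectangles for the Walsh and trigonometric systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Multiple Walsh and trigonometric Fourier series of $L^2$ functions are known to converge almost everywhere along every increasing sequence of rectangles. We prove this in $L^p$ for all $p>1$, which covers the square partial sums of Walsh series and the trigonometric sums $S_{N,N^2}$. For the Walsh system, we obtain a variational form of Rubio de Francia's inequality in the sharp range of exponents.
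\end{abstract}

\maketitle
\setcounter{secnumdepth}{1}

\section{Formulation of the results}
We begin with notation. The norm in $L^p$ is denoted by $\|\cdot\|_p$, and $p'=p/(p-1)$. If $R$ is a set of frequencies, then $S_Rf$ is the part of the Fourier expansion of $f$ (trigonometric or Walsh, according to the context) with indices in $R$. Constants $C$ depend only on the dimension and on the exponents involved. For numbers $u_t$ indexed by a set $A\subset\RR$ and for $1\le r<\infty$, we put
$$
 V^r_{t\in A}(u_t)=\sup_{t\in A}|u_t|+\sup_{t_0<\dots<t_m,\ t_j\in A}\Big(\sum_{j=1}^m|u_{t_j}-u_{t_{j-1}}|^r\Big)^{1/r}.
$$
For a family of functions, this quantity is computed pointwise.

Rubio de Francia's inequality \cite{Ru} states that
\begin{equation}\label{RF}
 \Big\|\Big(\sum_m|S_{I_m}f|^2\Big)^{1/2}\Big\|_p\le C\|f\|_p,\qquad 2\le p<\infty,
\end{equation}
for arbitrary disjoint intervals $I_m$. Its Walsh version is due to Osipov \cite{Os}. In several variables, with rectangles in place of intervals, it was proved by Journ\'e \cite{Jo} and, for the Walsh system, by Borovitskiy \cite{Bo}.

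To obtain information about pointwise convergence, one must let the intervals in \eqref{RF} depend on the point. In one variable this is possible if $l^2$ is replaced by $l^r$, $r>2$. This is the variational Carleson theorem of Oberlin, Seeger, Tao, Thiele, and Wright \cite{OSTTW}; for the Walsh system, see \cite{DL,HLP}. In two variables nothing of this kind holds for arbitrary rectangles, by Fefferman's example \cite{Fe1}. It is therefore natural to consider a nested sequence of rectangles $R_1\subset R_2\subset\cdots$.

For $f\in L^2$, the sums $S_{R_k}f$ converge almost everywhere by the argument of Tevzadze \cite{Te} and Fefferman \cite{Fe2}. For square sums of Walsh series this is a result of M\'oricz (see \cite{SWS}). One cuts the spectrum of $f$ along the path traced by the corners of the rectangles, and applies the one-dimensional theorem to each piece. In the trigonometric case this also works in $L^p$, $p>1$, if the cuts are flat, as they are for cubes and for dilates of a fixed polyhedron \cite{Fe2,Sj}. Variational versions of these trigonometric results are discussed in \cite{Da}.

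In general, cutting is not a bounded operation on $L^p$, $p\ne2$. For a curved cut this is the phenomenon of the ball multiplier \cite{Fe3}, and for the Walsh system even a straight cut fails (cf.\ \cite{Ha}). The almost everywhere convergence of the trigonometric sums $S_{N,N^2}f$ for $f\in L^p(\TT^2)$, $1<p<2$, is stated as an open problem in \cite{Pr1}; see \cite{Pr2} for later work on related operators. For the Walsh system, as far as we know, the case $1<p<2$ has been open even for squares. We solve both problems, for all nested sequences and in all dimensions.

\begin{Def}
For $n=\sum_{k\ge0}n_k2^k\in\ZZ_+$ and $x=\sum_{k\ge1}x_k2^{-k}\in[0,1)$ written in binary, the \emph{Walsh function} is $w_n(x)=(-1)^{\sum_k n_kx_{k+1}}$. The Walsh system on $[0,1)^d$ consists of the tensor products of these functions and is indexed by $\ZZ_+^d$.
\end{Def}

\begin{Th}\label{th1}
Let $R_k=[0,N_{k,1})\times\dots\times[0,N_{k,d})\subset\ZZ_+^d$, where the numbers $N_{k,i}\in\ZZ_+$ are nondecreasing in $k$. If $1<p<\infty$ and $r>\max(2,p')$, then the Walsh partial sums of every $f\in L^p([0,1)^d)$ satisfy
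\begin{equation}\label{main}
 \big\|V^r_k(S_{R_k}f)\big\|_p\le C\|f\|_p,
\end{equation}
where $C$ depends only on $d$, $p$, and $r$. The range of $r$ cannot be enlarged.
\end{Th}

\begin{Th}\label{th2}
Let $v_1,\dots,v_m\in\RR^d$, and let $R_1\subset R_2\subset\cdots$ be finite nonempty sets of the form
$$
 R_k=\{n\in\ZZ^d:\langle n,v_i\rangle\le N_{k,i},\ i=1,\dots,m\}.
$$
If $1<p<\infty$ and $r>\max(p,p')$, then \eqref{main} holds for the trigonometric partial sums of every $f\in L^p(\TT^d)$, with $C$ depending only on $m$, $p$, and $r$.
\end{Th}

Rectangles correspond to the case where the $v_i$ are the coordinate vectors and their negatives. In both theorems it follows that
$$
 \Big\|\sup_k|S_{R_k}f|\Big\|_p\le C\|f\|_p,\qquad 1<p<\infty.
$$
Since polynomials are dense, \emph{$S_{R_k}f\to f$ almost everywhere for every $f\in L^p$, $p>1$}, provided that the sets $R_k$ exhaust all frequencies. For $p\ge2$, Theorem~\ref{th1} is the $l^r$ form of \eqref{RF} for disjoint shells $R_l\setminus R_k$ that may be chosen anew at each point. The range in Theorem~\ref{th2} is sharp for $p\le2$ (see \cite[Section~2]{OSTTW}). We do not settle the trigonometric case $2<r\le p$.

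Our proof uses the Tevzadze--Fefferman splitting only in $L^2$, and only to find, at each point, a small number of moments at which the partial sums move appreciably. Each of these moments can be selected predictably with respect to one of the variables. The partial sum operator in that variable commutes with such a selection, so it can be removed by a vector-valued inequality, and we proceed by induction on the dimension. The localization behind this is standard in time-frequency analysis (see \cite{Th}). To reach all $r>2$ in Theorem~\ref{th1}, we extend the argument of \cite{Os} to intervals with predictable ends.

\section{Preliminaries}
\subsection{Blocks of Walsh frequencies}
Let $\FF_k$ be the algebra generated by the dyadic intervals of length $2^{-k}$ in $[0,1)$. Let $\EE_k$ be the corresponding conditional expectation, and let $\Delta_0=\EE_0$, $\Delta_{k+1}=\EE_{k+1}-\EE_k$. We write $S_n=S_{[0,n)}$. We recall that $S_{2^k}=\EE_k$ and $w_aw_b=w_{a\dotplus b}$, where $\dotplus$ is digitwise addition modulo~$2$.

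A \emph{block of rank $k$} is an interval $[j2^k,(j+1)2^k)\subset\ZZ_+$. For $n>0$, let $\nu(n)$ be the largest $k$ such that $2^k$ divides $n$, and let $\nu(0)=\infty$. On any finite interval of integers, $\nu$ attains its maximum at exactly one point.

\begin{Fact}\label{local}
Let $\omega$ be a block of rank $k$. Then $S_\omega$ commutes with multiplication by $\FF_k$-measurable functions, and $|S_\sigma h|$ is $\FF_k$-measurable for every $\sigma\subset\omega$. The operator $S_n$ commutes with multiplication by $\FF_k$-measurable functions if $k\le\nu(n)$.
\end{Fact}
Indeed, if $a\in\omega$, then $S_\omega h=w_a\EE_k(w_ah)$, and the spectrum of $w_aS_\sigma h$ lies in $[0,2^k)$. If $k\le\nu(n)$, then $[0,n)$ is a union of blocks of rank $k$.

We fix a large integer $M$; no constant will depend on it. Let $0<n\le2^M$. Starting at $n$ and repeating the step $m\mapsto m-2^{\nu(m)}$, we split $[0,n)$ into a family of blocks $\mathcal L(n)$. The step $m\mapsto m+2^{\nu(m)}$ splits $[n,2^M)$ into a family $\mathcal R(n)$. Each step leads to the nearest integer in its direction at which $\nu$ is larger. This gives the following form of \cite[Lemma~1]{Os}. Here the \emph{ends} of $[a,b)$ are $a$ and $b$.

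\begin{Fact}\label{whitney}
The blocks of $\mathcal L(n)$ have distinct ranks, and so do those of $\mathcal R(n)$. Let $\omega$ be one of them, of rank $k$. Then $\nu\le k$ at $n$ and at all integers strictly between $n$ and the end of $\omega$ farther from $n$. Moreover,
$$
 S_\omega h=w_m\Delta_{k+1}(w_mh),
$$
where $m=n$ for $\omega\in\mathcal L(n)$ and $m=n-1$ for $\omega\in\mathcal R(n)$.
\end{Fact}
The last formula holds because $m$ and $\omega$ lie in different halves of one block of rank $k+1$, so that $\omega\dotplus m=[2^k,2^{k+1})$.

\subsection{Martingale and vector-valued inequalities}
We use the square function inequality $\|h\|_p\le C\|(\sum_k|\Delta_kh|^2)^{1/2}\|_p$, $1<p<\infty$, for $l^2$-valued functions. It follows from the scalar one \cite{Bu} by randomization. For functions on $\RR$, we put $S_\xi h=(\ind_{(-\infty,\xi)}\widehat h)^\vee$.

\begin{Fact}\label{vector}
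If $1<p,q<\infty$, then for arbitrary indices $n_j$
$$
 \Big\|\Big(\sum_j|S_{n_j}h_j|^q\Big)^{1/q}\Big\|_p\le C\Big\|\Big(\sum_j|h_j|^q\Big)^{1/q}\Big\|_p,
$$
both for Walsh sums and for Fourier integrals on $\RR$.
\end{Fact}
On $\RR$ this is, after modulation, the $l^q$-valued inequality for the Hilbert transform \cite[Chapter~5]{Gr}. In the Walsh case, Fact~\ref{whitney} lets us replace the operators $S_{n_j}$ by martingale transforms with coefficients $0$ and $1$. The resulting diagonal operator is bounded on $L^q(l^q)$ by \cite{Bu}. If a function has mean zero and is supported on a dyadic interval, then its image is supported on the same interval. So the Calder\'on--Zygmund decomposition gives the weak type $(1,1)$, and interpolation and duality give the rest.

The next statement is Garsia's lemma \cite{Ga}.
\begin{Fact}\label{garsia}
Let $X_k\ge0$, $0\le k\le M$, be $\FF_k$-measurable, and let $\EE_k\sum_{j\ge k}X_j\le\EE_kY$ for all $k$. Then $\|\sum_kX_k\|_s\le s\|Y\|_s$ for $1\le s<\infty$.
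\end{Fact}
For $s>1$, it suffices to put $A_k=\sum_{j\le k}X_j$, to integrate the inequality $A_M^s\le s\sum_k(A_k^{s-1}-A_{k-1}^{s-1})\sum_{j\ge k}X_j$, and to apply H\"older's inequality.

\subsection{Variation norms}
Let $1\le\alpha<\beta$. On a set of at most $K$ points we have $V^\alpha\le K^{1/\alpha-1/\beta}V^\beta$. On any set,
\begin{equation}\label{convex}
 V^\beta_t(u_t)\le3\,V^\alpha_t(u_t)^{\alpha/\beta}\big(\sup\nolimits_t|u_t|\big)^{1-\alpha/\beta}.
\end{equation}
Also, $V^2_t(u_t)\le3(\sum_t|u_t|^2)^{1/2}$. Young's inequality \cite{Yo} says that for $1\le\alpha<2$ and finite sequences $x_j$, $y_j$,
\begin{equation}\label{young}
 \Big|\sum_jx_{j-1}(y_j-y_{j-1})\Big|+\Big|\sum_jx_j(y_j-y_{j-1})\Big|\le C\,V^\alpha_j(x_j)\,V^\alpha_j(y_j).
\end{equation}

The only deep result we need is the one-dimensional variational Carleson theorem in $L^2$. See \cite{DL,HLP} for the Walsh case and \cite[Theorem~1.2]{OSTTW} for the line.
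\begin{Th}\label{carleson}
Let $\rho>2$. Then $\|V^\rho_{n\in\ZZ_+}(S_nh)\|_2\le C\|h\|_2$ for the Walsh sums of $h\in L^2([0,1))$, and $\|V^\rho_{\xi\in\RR}(S_\xi h)\|_2\le C\|h\|_2$ for $h\in L^2(\RR)$.
\end{Th}

\section{Auxiliary lemmas}
The first three lemmas concern the Walsh system in one variable.

\begin{Def}
A \emph{predictable partition} $\Xi$ assigns to each $x\in[0,1)$ a set $\Xi(x)\subset\{0,1,\dots,2^M\}$ that contains $0$ and $2^M$, in such a way that
$$
 \{n\in\Xi\}:=\{x:n\in\Xi(x)\}\in\FF_{\nu(n)},\qquad0<n<2^M.
$$
A \emph{gap} at $x$ is an interval $[a,b)$ whose ends are consecutive points of $\Xi(x)$.
\end{Def}
The union of two predictable partitions is predictable. By Fact~\ref{local},
\begin{equation}\label{commute}
 \ind_{\{n\in\Xi\}}S_nh=S_n\big(\ind_{\{n\in\Xi\}}h\big).
\end{equation}
All our partitions will come from the following construction.

\begin{Le}\label{marking}
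Suppose that each nonempty interval $\sigma\subset[0,2^M)$ is declared heavy or light at each point $x$. Suppose that the set where $\sigma$ is heavy belongs to $\FF_k$ whenever $\sigma$ lies in a block of rank $k$. Then there is a predictable partition $\Xi$ with the following properties at every point $x$.
\begin{enumerate}
\item[(a)] There are at least $(\#\Xi(x)-2)/2$ pairwise disjoint heavy intervals.
\item[(b)] Let $a<b$, and let no point of $\Xi(x)$ lie strictly between $a$ and $b$. Then either $[a,b)$ is a disjoint union of at most two light intervals, or $b=a+1$ and $a,b\in\Xi(x)$.
\end{enumerate}
\end{Le}
\begin{proof}
We examine the numbers $0<c<2^M$ in order of increasing $k=\nu(c)$. We include $c$ in $\Xi(x)$ if and only if some interval
$$
 [a,c)\subset[c-2^k,c)\qquad\text{or}\qquad[c,b)\subset[c,c+2^k)
$$
is heavy at $x$ and has no point of $\Xi(x)$ strictly between its ends. The integers strictly between these ends have $\nu<k$, so they have already been examined. By induction, the decision about $c$ is $\FF_k$-measurable.

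For each included point $c$, fix one interval that caused its inclusion. The intervals of the first type are pairwise disjoint, and so are those of the second type. This proves (a).

In (b), suppose first that $b-a\ge2$. Let $c$ be the point strictly between $a$ and $b$ at which $\nu$ is largest. Then $c-2^{\nu(c)}\le a$ and $b\le c+2^{\nu(c)}$. Since $c\notin\Xi(x)$, both $[a,c)$ and $[c,b)$ are light. If $b=a+1$ and $[a,b)$ is heavy, then both ends belong to $\Xi(x)$ by construction.
\end{proof}

Next comes a version of \eqref{RF} in which the intervals depend on the point and the function depends on the frequency. It is needed only for the case $2<r\le p$ of Theorem~\ref{th1}. The splitting of an interval into two martingale parts is taken from~\cite{Os}.

\begin{Le}\label{rubio}
Let $2\le p<\infty$, $\rho>2$, and $\eta=1-2/\rho$. Let $G_0,\dots,G_{2^M}\in L^p$ and $W=V^\rho_n(G_n)$. For a predictable partition $\Xi$, put
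$$
 D(\Xi)(x)=\Big(\sum_{[a,b)\ \text{a gap at }x}|S_bG_b(x)-S_aG_a(x)|^2\Big)^{1/2}.
$$
If $\#\Xi\le K$ everywhere, then $\|D(\Xi)\|_p\le CK^{2\eta}\|W\|_p$.
\end{Le}
\begin{proof}
For $a<b$, let $c$ be the point of the closed interval $[a,b]$ at which $\nu$ is largest. Then
\begin{equation}\label{three}
 S_bG_b-S_aG_a=S_{[a,c)}G_a+S_{[c,b)}G_b+S_c(G_b-G_a).
\end{equation}
If $c=0$, the last term vanishes. Otherwise, the set where $[a,b)$ is a gap belongs to $\FF_{\nu(c)}$, so its indicator commutes with $S_c$. By Fact~\ref{vector}, the contribution of the last term to $\|D(\Xi)\|_p$ is at most
$$
 C\Big\|\Big(\sum_{\text{gaps}}|G_b-G_a|^2\Big)^{1/2}\Big\|_p\le CK^{\eta/2}\|W\|_p.
$$

We turn to the first term, which vanishes for $a=0$. For $0<a<2^M$ and $\omega\in\mathcal R(a)$, let $E(a,\omega)$ be the set of points at which some gap starts at $a$ and contains $\omega$. For all other pairs, let $E(a,\omega)$ be empty. By Fact~\ref{whitney}, $E(a,\omega)\in\FF_{\rk\omega}$. The interval $[a,c)$ is the union of the blocks of $\mathcal R(a)$ that lie in $[a,b)$. Thus we must estimate the $L^p(l^2)$-norm of the sequence
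$$
 A_a=\sum_{\omega\in\mathcal R(a)}\ind_{E(a,\omega)}S_\omega G_a.
$$
Again by Fact~\ref{whitney}, multiplication by $w_{a-1}$ turns the terms of this sum into martingale differences of distinct orders. Put
$$
 g_\omega=\sum_a\ind_{E(a,\omega)}G_a,\qquad h_\omega=S_\omega g_\omega=\sum_a\ind_{E(a,\omega)}S_\omega G_a.
$$
For fixed $\omega$ the sets $E(a,\omega)$ are disjoint. So the square function inequality for $\{w_{a-1}A_a\}_a$ gives
\begin{equation}\label{sq}
 \Big\|\Big(\sum_a|A_a|^2\Big)^{1/2}\Big\|_p\le C\Big\|\Big(\sum_\omega|h_\omega|^2\Big)^{1/2}\Big\|_p.
\end{equation}

Fix a dyadic interval $I$ of length $2^{-k}$, and let $h=\sum_{\rk\omega\ge k}\ind_Ih_\omega$. The term with index $\omega$ has spectrum in $\omega$ and vanishes outside $E_\omega=\bigcup_aE(a,\omega)$. If two different blocks intersect, then their sets $E_\omega$ are disjoint. Hence the terms are orthogonal.

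If $n$ lies strictly between the ends of $\omega$, then $E_\omega$ does not meet $\{n\in\Xi\}$. By \eqref{commute}, $S_n(\ind_Ih_\omega)$ then vanishes on $\{n\in\Xi\}$. Consequently, if $[a,b)$ is a gap at $x\in I$, then
$$
 S_bh(x)-S_ah(x)=\sum_{\omega\subset[a,b),\ \rk\omega\ge k}h_\omega(x).
$$
It follows that
$$
 \|h\|_2^2=\sum_{\rk\omega\ge k}\int_Ig_\omega\overline{h_\omega}=\int_I\sum_{\text{gaps}}G_a\,\overline{(S_bh-S_ah)}.
$$
We apply \eqref{young} on $\Xi(x)$ with $\alpha=\rho'$. Since $1/\rho'-1/\rho=\eta$, Theorem~\ref{carleson} yields
$$
 \|h\|_2^2\le CK^{2\eta}\int_IW\,V^\rho_n(S_nh)\le CK^{2\eta}\|\ind_IW\|_2\|h\|_2.
$$
As $I$ was arbitrary, this means that
$$
 \EE_k\sum_{\rk\omega\ge k}|h_\omega|^2\le CK^{4\eta}\,\EE_k(W^2).
$$
The function $X_k=\sum_{\rk\omega=k}|h_\omega|^2$ is $\FF_k$-measurable by Fact~\ref{local}. So Fact~\ref{garsia} with $s=p/2$ bounds \eqref{sq} by $CK^{2\eta}\|W\|_p$.

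The second term in \eqref{three} is treated in the same way. We use gaps that end at $b$, the family $\mathcal L(b)$, the factor $w_b$, and the second sum in \eqref{young}.
\end{proof}

\begin{Le}\label{onmarks}
Let $\Xi$ be a predictable partition and $\kappa(x)=\#\Xi(x)$. Let $0<\eps<1$, and define $\rho>2$ by $1-2/\rho=\eps/6$. Then for any $G_0,\dots,G_{2^M}\in L^p$,
\begin{align}
 \Big\|\kappa^{-\eps}\max_{n\in\Xi}|S_nG_n|\Big\|_p&\le C\Big\|\max_n|G_n|\Big\|_p,&&1<p<\infty,\label{max}\\
 \big\|\kappa^{-\eps}\,V^2_{n\in\Xi}(S_nG_n)\big\|_p&\le C\big\|V^\rho_n(G_n)\big\|_p,&&2\le p<\infty.\label{var}
\end{align}
\end{Le}
\begin{proof}
It suffices to prove both estimates when $\kappa\le K$ everywhere, without the factor $\kappa^{-\eps}$ and with the constant $CK^{\eps/2}$. Indeed, order the numbers $0<n<2^M$ in a fixed way so that $\nu$ is nondecreasing. Keep in $\Xi(x)$ only $0$, $2^M$, and the first $K-2$ other points. The new partition is predictable and coincides with $\Xi$ on the set $\{K/2<\kappa\le K\}$. It remains to sum over $K=2,4,8,\dots$.

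So let $\kappa\le K$. By \eqref{commute} and Fact~\ref{vector} with $q=2/\eps$,
$$
 \Big\|\max_{n\in\Xi}|S_nG_n|\Big\|_p\le\Big\|\Big(\sum_n\big|S_n(\ind_{\{n\in\Xi\}}G_n)\big|^q\Big)^{1/q}\Big\|_p\le CK^{1/q}\Big\|\max_n|G_n|\Big\|_p.
$$

For \eqref{var} we use a Rademacher--Menshov argument. Put $\Xi_0=\Xi$. Given $\Xi_j$, call $[a,b)$ heavy at $x$ if at least four points of $\Xi_j(x)$ lie strictly between $a$ and $b$. Lemma~\ref{marking} applies and gives a partition $\Xi_{j+1}$ with
$$
 \#\Xi_{j+1}-2\le(\#\Xi_j-2)/2.
$$
At most seven points of $\Xi_j(x)$ lie strictly between consecutive points of $\Xi_{j+1}(x)$. For some $l\le1+\log_2K$, we have $\Xi_l\equiv\{0,2^M\}$.

Fix $x$ and write $u_n=S_nG_n(x)$. For $n\in\Xi_j(x)$, let $\pi(n)$ be the largest point of $\Xi_{j+1}(x)$ not exceeding $n$. Then $u_n-u_{\pi(n)}$ is a sum of at most seven increments over gaps of $\Xi_j\cup\Xi_{j+1}$, and each gap occurs for at most seven values of $n$. Since $\pi$ is nondecreasing,
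$$
 V^2_{n\in\Xi_j}(u_n)\le V^2_{n\in\Xi_{j+1}}(u_n)+21\,D(\Xi_j\cup\Xi_{j+1}).
$$
Also $V^2_{n\in\Xi_l}(u_n)=2D(\Xi_l)$, because $u_0=0$. Summing over $j$ and using Lemma~\ref{rubio}, we obtain the constant $CK^{\eps/3}(1+\log_2K)\le CK^{\eps/2}$.
\end{proof}

For Fourier integrals, identity \eqref{commute} has no exact analogue. We replace it by averaging over a frequency interval. The next lemma plays the role of Lemma~\ref{marking} and \eqref{max} together.

\begin{Le}\label{line}
Let $1<s<p<\infty$, $\delta=2/s-2/p$, $1\le r<\infty$, and $\lambda>0$. Let $\Lambda\subset\RR$ be a compact interval, and let $h\in L^2(\RR)$. Let $G_\xi(x)$ be a measurable function on $\Lambda\times\RR$ such that $V^r_{\xi\in\Lambda}(G_\xi)\le W\in L^p(\RR)$. For closed intervals $J\subset\Lambda$ of positive length, put
$$
 o(J,x)=\sup_{a,b\in J}\Big|\int_a^b\widehat h(\xi)e^{2\pi i\xi x}\,d\xi\Big|,\qquad U_J(x)=\frac1{|J|}\int_JS_\xi G_\xi(x)\,d\xi.
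$$
Define
$$
 \Phi(x)=\sup_{L:\ o(L,x)>\lambda}\ \inf_{J\subset L}|U_J(x)|,
$$
where $L$ and $J$ run over such intervals and $\sup\emptyset=0$. Then
$$
 \|\Phi\|_s\le C\big(\|h\|_2/\lambda\big)^\delta\|W\|_p.
$$
\end{Le}
\begin{proof}
We take a jointly measurable version of $S_\xi G_\xi(x)$. It is enough to consider $L$ and $J$ with rational ends, so $\Phi$ is measurable. The quantity $o(J,x)$ is continuous and monotone in $J$, and it is subadditive when $J$ is cut into two intervals. If we write $e^{2\pi i\xi x'}=e^{2\pi i\xi(x'-x)}e^{2\pi i\xi x}$ and integrate by parts, we get
\begin{equation}\label{stable}
 o(J,x')\le(1+2\pi|J||x-x'|)\,o(J,x).
\end{equation}

Put $\mu=\lambda/31$. Call a box $I\times J$ \emph{admissible} if $I\subset\RR$ is a dyadic interval, $1\le|I||J|<2$, and $o(J,x)=\mu$ for some $x\in I$. By \eqref{stable}, we then have
\begin{equation}\label{comparable}
 \mu/14\le o(J,x)\le14\mu\qquad\text{for all }x\in I.
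\end{equation}
Since $\mu\le|J|^{1/2}\|h\|_2$ and $|J|\le|\Lambda|$, only finitely many lengths $|I|$ occur. We go through these lengths in decreasing order. At each stage we select a maximal family of admissible boxes that are disjoint from each other and from the boxes selected earlier. Let $\mathcal B$ be the resulting family; it is at most countable. Every admissible box $I_0\times J_0$ meets a box $I\times J\in\mathcal B$ with $I\supset I_0$.

We claim that
\begin{equation}\label{dominate}
 \Phi(x)\le\sup\{|U_J(x)|:I\times J\in\mathcal B,\ x\in I\}.
\end{equation}
Let $o(L,x)>\lambda$. Cut $L$ into three consecutive intervals $L_-$, $J_0$, $L_+$ such that $o(L_-,x)=15\mu$ and $o(J_0,x)=\mu$. Then $o(L_+,x)>15\mu$. There is an admissible box $I_0\times J_0$ with $x\in I_0$. Hence there is a box $I\times J\in\mathcal B$ with $x\in I$ and $J\cap J_0\ne\emptyset$. By \eqref{comparable}, $J$ contains neither $L_-$ nor $L_+$. So $J\subset L$, and \eqref{dominate} follows.

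Let $\kappa=\sum_{\mathcal B}\ind_I$ and $\tilde\kappa=\sum_{\mathcal B}\ind_{3I}$. The selected boxes over a point $x$ have disjoint intervals $J$, so \eqref{comparable} gives $\kappa^{1/3}\le14\mu^{-1}V^3_\xi(S_\xi h)$. Let $\mathcal M$ be the Hardy--Littlewood maximal operator. We have $\ind_{3I}\le C\mathcal M\ind_I$. The Fefferman--Stein inequality in $L^2(l^3)$ (see \cite[Chapter~5]{Gr}) and Theorem~\ref{carleson} show that
\begin{equation}\label{count}
 \|\tilde\kappa^{1/3}\|_2\le C\|\kappa^{1/3}\|_2\le C\|h\|_2/\lambda.
\end{equation}

For $B=I\times J\in\mathcal B$, write $U_J=U_B'+U_B''$, where $G_\xi$ is replaced by $\ind_{3I}G_\xi$ in $U_B'$. Put $q=3/\delta>1$. We parametrize each $J$ linearly by $[0,1]$, and apply Minkowski's inequality and Fact~\ref{vector}. This gives
\begin{equation}\label{near}
 \Big\|\Big(\sum_{B\in\mathcal B}|U_B'|^q\Big)^{1/q}\Big\|_s\le C\big\|\tilde\kappa^{1/q}W\big\|_s.
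\end{equation}
For $x\in I$, the remaining part is
$$
 U_B''(x)=\int_{\RR\setminus3I}\Big(\frac1{|J|}\int_Je^{2\pi i\xi(x-x')}G_\xi(x')\,d\xi\Big)\frac{dx'}{2\pi i(x-x')}.
$$
Here $v=|x-x'|\ge|I|\ge1/|J|$. Cut $J$ into at most $v|J|$ full periods of the exponential and a shorter remainder. The integral over a full period is at most $1/v$ times the oscillation of $G_\xi(x')$ on it. By H\"older's inequality, the sum of these oscillations is at most $(v|J|)^{1-1/r}W(x')$. The remainder contributes at most $W(x')/v$. Therefore the expression in parentheses is at most $2(|I|/v)^{1/r}W(x')$ in modulus, and $|U_B''|\le C\mathcal MW$ on $I$.

Since $\tilde\kappa\ge1$ on every selected $I$, estimates \eqref{dominate} and \eqref{near} now give
$$
 \|\Phi\|_s\le C\big\|\tilde\kappa^{\delta/3}\mathcal MW\big\|_s\le C\|\tilde\kappa^{1/3}\|_2^\delta\,\|W\|_p.
$$
It remains to use \eqref{count}.
\end{proof}

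The last lemma is common to both systems. We say that an operator $T$ has \emph{restricted type} $p$ if $\|Tf\|_p\le C|F|^{1/p}$ whenever $|f|\le\ind_F$ and $|F|<\infty$. If a sublinear operator has restricted type $p$ for all $p$ in an open subinterval of $(1,\infty)$, then it is bounded on $L^p$ for these $p$ (see \cite[Section~1.4]{Gr}).

\begin{Le}\label{endgame}
Let $\{P_t\}$ be a finite sequence of linear operators, and let $B>0$. Suppose that $\|V^\rho_t(P_tf)\|_2\le C\|f\|_2$ for every $\rho>2$. Suppose also that
\begin{equation}\label{level}
 \Big\|\Big(\max_t|P_tf|-B\lambda\Big)_+\Big\|_s\le C(1+\lambda^{-\delta})|F|^{1/s}
\end{equation}
whenever $1<s<\infty$, $0<\delta<2/s$, $\lambda>0$, and $|f|\le\ind_F$. Then $f\mapsto V^r_t(P_tf)$ is bounded on $L^p$ for $1<p<\infty$ and $r>\max(p,p')$. Its norm is controlled by $p$, $r$, $B$, and the constants in the hypotheses.
\end{Le}
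\begin{proof}
Write $P^*f=\max_t|P_tf|$. By \eqref{level},
$$
 |\{P^*f>(B+1)\lambda\}|\le C\lambda^{-s}(1+\lambda^{-\delta})^s|F|.
$$
Given $p_1\in(1,\infty)$, we use this with $s(1+\delta)<p_1$ for $\lambda\le1$, and with $s>p_1$ for $\lambda>1$. Integration in $\lambda$ shows that $P^*$ has restricted type $p_1$.

Now let $r'<p<r$. Choose $\rho\in(2,r)$ so close to $2$ that $\theta=\rho/r$ satisfies $\theta/2<1/p<1-\theta/2$. Then $1/p=\theta/2+(1-\theta)/p_1$ for some $p_1\in(1,\infty)$. By \eqref{convex} and H\"older's inequality,
$$
 \|V^r_t(P_tf)\|_p\le3\,\|V^\rho_t(P_tf)\|_2^\theta\,\|P^*f\|_{p_1}^{1-\theta}\le C|F|^{1/p}.
$$
Thus we have restricted type for all $p\in(r',r)$, and the lemma follows.
\end{proof}

\section{Proof of Theorem~\ref{th1}}
By monotone convergence, we may assume that there are finitely many rectangles and that all $N_{k,i}\le2^M$. Their corners lie on a lattice path $\gamma(t)$, $t=0,1,\dots,d2^M$, that goes from $0$ to $(2^M,\dots,2^M)$ and increases one coordinate by $1$ at each step. A superscript $i$ will indicate that an operator acts in the $i$th variable. Put
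$$
 P_t=\prod_{j=1}^dS^j_{\gamma_j(t)},\qquad Q^i_t=\prod_{j\ne i}S^j_{\gamma_j(t)}.
$$
It suffices to estimate the variation of $u_t=P_tf$. We argue by induction on $d$. By Fubini's theorem, the induction hypothesis gives
\begin{equation}\label{hyp}
 \|V^r_t(Q^i_tf)\|_p\le C\|f\|_p,\qquad1<p<\infty,\quad r>\max(2,p').
\end{equation}
For $d=1$ the operator $Q^1_t$ is the identity and \eqref{hyp} is trivial, so the induction starts.

\subsection{The splitting in $L^2$}
As in \cite{Te,Fe2}, let $f_i$ be the sum of the functions $(P_t-P_{t-1})f$ over the steps $t$ made in direction $i$. These functions have disjoint spectra, so $\|f_i\|_2\le\|f\|_2$. The spectrum of such a function lies in the hyperplane $n_i=\gamma_i(t)-1$. Hence $S^i_{\gamma_i(t')}$ preserves it if $t'\ge t$ and annihilates it otherwise. Therefore,
\begin{equation}\label{split}
 u_t=\sum_{i=1}^dS^i_{\gamma_i(t)}f_i.
\end{equation}
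By Theorem~\ref{carleson}, $\|V^\rho_t(u_t)\|_2\le C\|f\|_2$ for all $\rho>2$.

\subsection{Selection of moments}
Let $|f|\le\ind_F$ and $\lambda>0$. Fix $i$ and write $z=(x,y)$, where $x$ is the $i$th variable and $y$ stands for the others. For fixed $y$, call an interval $\sigma$ heavy at $x$ if $|S^i_\sigma f_i(x,y)|>\lambda$. By Fact~\ref{local}, Lemma~\ref{marking} applies. It gives sets $\Xi_i(z)$ that form a predictable partition in $x$ for each $y$. They depend measurably on $z$, because $f_i$ is a Walsh polynomial. By part (a) of that lemma,
\begin{equation}\label{kappa}
 \kappa_i:=\#\Xi_i\le2+2(Z_i/\lambda)^3,\qquad\text{where}\quad Z_i=V^3_n(S^i_nf_i).
\end{equation}
By Theorem~\ref{carleson}, $\|Z_i\|_2\le C|F|^{1/2}$.

Let $1<s<\infty$, $0<\delta<2/s$, $\eps=\delta/3$, and $1/s_1=1/s-\delta/2$. Then \eqref{kappa} and H\"older's inequality give the implication
\begin{equation}\label{holder}
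\begin{gathered}
 \|\kappa_i^{-\eps}Y\|_q\le C|F|^{1/q}\quad\text{for }q=s,\,s_1\\
 \Longrightarrow\quad\|Y\|_s\le C(1+\lambda^{-\delta})|F|^{1/s}.
\end{gathered}
\end{equation}

Let $t_i^-(n)$ and $t_i^+(n)$ be the first and the last moments $t$ at which $\gamma_i(t)=n$. Put
$$
 T_i^\pm(z)=\{t_i^\pm(n):n\in\Xi_i(z)\},\qquad T_i(z)=T_i^-(z)\cup T_i^+(z).
$$
The following two statements hold at every point $z$.
\begin{enumerate}
\item[(i)] If $t'\le t$ and $(t',t]$ meets none of the sets $T_i^-$, then $|u_t-u_{t'}|\le2d\lambda$.
\item[(ii)] For every $t\ge1$, either $|u_t-u_{t-1}|\le2\lambda$, or $t-1$ and $t$ belong to the same set $T_i$.
\end{enumerate}
Indeed, in (i) the interval $(\gamma_i(t'),\gamma_i(t)]$ contains no point of $\Xi_i$. By Lemma~\ref{marking}(b), each term in \eqref{split} changes by at most $2\lambda$. In (ii), let $i$ be the direction of the step and $n=\gamma_i(t)$. Then $u_t-u_{t-1}=S^i_{[n-1,n)}f_i$, $t-1=t_i^+(n-1)$, and $t=t_i^-(n)$. So Lemma~\ref{marking}(b) applies again.

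\subsection{The case $r>\max(p,p')$}
Put $G^i_n=Q^i_{t_i^-(n)}f$, so that $u_{t_i^-(n)}=S^i_nG^i_n$. Since $0\in T_i^-$, statement (i) gives
$$
 \max_t|u_t|\le2d\lambda+\sum_{i=1}^d\max_{n\in\Xi_i}|S^i_nG^i_n|.
$$
We apply \eqref{max} for each $y$, integrate in $y$, and use \eqref{hyp}. For $1<q<\infty$ we obtain
$$
 \Big\|\kappa_i^{-\eps}\max_{n\in\Xi_i}|S^i_nG^i_n|\Big\|_q\le C\Big\|\max_t|Q^i_tf|\Big\|_q\le C|F|^{1/q}.
$$
By \eqref{holder}, condition \eqref{level} holds with $B=2d$. So Lemma~\ref{endgame} gives \eqref{main} for $r>\max(p,p')$. This includes the whole range for $p\le2$, as well as the maximal inequality for all $p$.

\subsection{The case $p>2$, $r>2$}
Now let $s\ge2$, and let $\rho$ be as in Lemma~\ref{onmarks}. Put $H^i_n=Q^i_{t_i^+(n)}f-Q^i_{t_i^-(n)}f$. Then $u_{t_i^+(n)}-u_{t_i^-(n)}=S^i_nH^i_n$. Since $1/2-1/\rho\le\eps$, we have
$$
 V^2_{t\in T_i}(u_t)\le V^2_{n\in\Xi_i}(S^i_nG^i_n)+3\kappa_i^{\eps}\Big(\sum_n|S^i_nH^i_n|^\rho\Big)^{1/\rho}.
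$$
Both $V^\rho_n(G^i_n)$ and $(\sum_n|H^i_n|^\rho)^{1/\rho}$ are at most $V^\rho_t(Q^i_tf)$. We use \eqref{var} for the first term and Fact~\ref{vector} for the second. Then \eqref{hyp} and \eqref{holder} give
\begin{equation}\label{vT}
 \big\|V^2_{t\in T_i}(u_t)\big\|_s\le C(1+\lambda^{-\delta})|F|^{1/s}.
\end{equation}

Put $A=4(d+1)^2$ and fix $z$. We claim that if $t<t'$ and $|u_{t'}-u_t|>A\lambda$, then $[t,t']$ contains two points of the same set $T_i$ at which the values of $u$ differ by more than $\lambda$.

Suppose not. By (i), every value of $u$ on $[t,t']$ is within $2d\lambda$ either of $u_t$ or of a value of $u$ on some $T_i\cap[t,t']$. So these values are covered by $d+1$ discs of radius $(2d+1)\lambda$. By (ii), consecutive values differ by at most $2\lambda$. Hence the polygonal line through them is covered by $d+1$ discs of radius $(2d+2)\lambda$. Projecting to the straight line through $u_t$ and $u_{t'}$, we get $|u_{t'}-u_t|\le A\lambda$, a contradiction.

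Let $\mathcal N_\lambda(z)$ be the largest number of pairs $t_1<t_1'\le t_2<t_2'\le\cdots$ such that $|u_{t_j'}(z)-u_{t_j}(z)|>A\lambda$. The claim shows that
$$
 \lambda\,\mathcal N_\lambda^{1/2}\le\sum_{i=1}^dV^2_{t\in T_i}(u_t).
$$
If $s\ge\max(2,2p/r)$, then $\mathcal N_\lambda^{p/r}\le\mathcal N_\lambda^{s/2}$, because $\mathcal N_\lambda$ takes integer values. Therefore \eqref{vT} implies that
$$
 \big\|\lambda\,\mathcal N_\lambda^{1/r}\big\|_p^p\le C\lambda^{p-s}(1+\lambda^{-\delta})^s|F|.
$$
Since $\max(2,2p/r)<p$, for $\lambda\le1$ we can take $s$ and $\delta$ with $s(1+\delta)<p$. For $\lambda>1$ we take $s>p$. Sorting the increments of $u$ by size, we obtain
$$
 \|V^r_t(u_t)\|_p\le\Big\|\max_t|u_t|\Big\|_p+2A\sum_{j\in\ZZ}\big\|2^j\mathcal N_{2^j}^{1/r}\big\|_p\le C|F|^{1/p}.
$$
Thus we have restricted type for all $p>2$. This proves \eqref{main} and completes the induction.

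\subsection{Sharpness}
Taking cubes and functions of one variable, we may assume that $d=1$. Let $f=\sum_{n<2^M}w_n$, so that $\|f\|_p^p=2^{M(p-1)}$. If $0\le k<M$ and $2^{-k-1}\le x<2^{-k}$, then $|S_\omega f(x)|=2^k$ for each of the $2^{M-k}$ blocks $\omega\subset[0,2^M)$ of rank $k$. Hence $\|V^r_n(S_nf)\|_p^p\ge\frac M2\|f\|_p^p$ for $r\le p'$.

Next, let $f=\sum_{k<M}w_{2^k}$, so that $\|f\|_p\le C\sqrt M$. Its partial sums form a simple random walk. By \cite{Qi}, their $2$-variation is at least a constant times $\sqrt{M\log\log M}$ on a set whose measure tends to $1$. So \eqref{main} also fails for $r\le2$.\qed

\section{Proof of Theorem~\ref{th2}}
\subsection{Fourier integrals}
We first prove that for any finite sequence of points $\xi^k\in\RR^m$ that is nondecreasing in each coordinate,
\begin{equation}\label{euclid}
 \big\|V^r_k\big(S^1_{\xi^k_1}\cdots S^m_{\xi^k_m}f\big)\big\|_p\le C\|f\|_p,\qquad r>\max(p,p').
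\end{equation}
We use induction on $m$. Join the points by a continuous path $\gamma(t)$, $0\le t\le1$, that is nondecreasing in each coordinate and consists of finitely many segments parallel to the axes. Define $P_t$ and $Q^i_t$ as before, and put $\Lambda_i=[\gamma_i(0),\gamma_i(1)]$.

For $f\in L^2$, let $f_i$ be the sum of the increments of $P_tf$ over the segments in direction $i$. Then $\|f_i\|_2\le\|f\|_2$, and the spectrum of $f_i$ in the $i$th variable lies in $\Lambda_i$. Comparing multipliers, as in \eqref{split}, we see that
\begin{equation}\label{split2}
 u_t:=P_tf=P_0f+\sum_{i=1}^mS^i_{\gamma_i(t)}f_i.
\end{equation}
By Theorem~\ref{carleson}, this gives the $L^2$ hypothesis of Lemma~\ref{endgame}. It also provides a version of $u_t(z)$ that is continuous in $t$ for almost every $z$. The same applies to $Q^i_tf$. So the induction hypothesis and monotone convergence give
\begin{equation}\label{hyp2}
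 \big\|V^r_{t\in[0,1]}(Q^i_tf)\big\|_p\le C\|f\|_p,\qquad r>\max(p,p'),
\end{equation}
for $f\in L^2\cap L^p$. For $m=1$ this is trivial.

It remains to verify \eqref{level}. Let $|f|\le\ind_F$, $\lambda>0$, $1<s<\infty$, and $0<\delta<2/s$. Define $p$ by $1/p=1/s-\delta/2$, and fix $r>\max(p,p')$. For $\xi\in\Lambda_i$, let $t_i(\xi)$ be the first moment at which $\gamma_i(t)=\xi$. On almost every line parallel to the $i$th axis, we apply Lemma~\ref{line} to
$$
 \Lambda=\Lambda_i,\qquad h=f_i,\qquad G_\xi=Q^i_{t_i(\xi)}f,\qquad W=V^r_t(Q^i_tf).
$$
Note that $S^i_\xi G_\xi=u_{t_i(\xi)}$. Denote the functions $o$ and $\Phi$ of that lemma by $o_i(J,z)$ and $\Phi_i(z)$. Their definitions show that they are measurable in all variables. We have $\delta s/2+s/p=1$, so H\"older's inequality in the other variables and \eqref{hyp2} give
\begin{equation}\label{Phi}
 \|\Phi_i\|_s\le C\lambda^{-\delta}\|f_i\|_2^\delta\|W\|_p\le C\lambda^{-\delta}|F|^{1/s}.
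\end{equation}

Fix $z$ outside a null set, and fix $t$. Let $t'$ be the smallest moment in $[0,t]$ such that
$$
 o_i\big([\gamma_i(t'),\gamma_i(t)],z\big)\le2\lambda\qquad\text{for all }i,
$$
where $o_i=0$ for degenerate intervals. By \eqref{split2}, all values of $u$ on $[t',t]$ are within $2m\lambda$ of $u_t(z)$. If $t'=0$, then $|u_t(z)|\le2m\lambda+|P_0f(z)|$.

If $t'>0$, then by continuity $o_i(L,z)=2\lambda$ for some $i$, where $L=[\gamma_i(t'),\gamma_i(t)]$. For $\xi$ in the interior of $L$ we have $t_i(\xi)\in[t',t]$. So the average of $u_{t_i(\xi)}(z)$ over any interval $J\subset L$ is within $2m\lambda$ of $u_t(z)$. Hence $|u_t(z)|\le2m\lambda+\Phi_i(z)$. Thus,
$$
 \sup_t|P_tf|\le2m\lambda+|P_0f|+\sum_{i=1}^m\Phi_i
$$
almost everywhere. By the M.~Riesz theorem, $\|P_0f\|_s\le C|F|^{1/s}$. Together with \eqref{Phi}, this gives \eqref{level}. Now Lemma~\ref{endgame} proves \eqref{euclid}.

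\subsection{Fourier series}
We finish with the usual transference argument (cf.\ \cite[Section~4.3]{Gr}). We may assume that there are finitely many sets $R_k$ and that $f$ is a trigonometric polynomial. Replacing $N_{k,i}$ by $\max_{n\in R_k}\langle n,v_i\rangle$ does not change $R_k$ and makes these numbers nondecreasing in $k$.

Choose $\eps>0$ so that no number $\langle n,v_i\rangle$ with $\widehat f(n)\ne0$ lies in any of the intervals $(N_{k,i},N_{k,i}+2\eps]$. Put $\xi^k_i=N_{k,i}+\eps$. Let $\varphi$ be a Schwartz function on $\RR^m$ with $\|\varphi\|_p=1$ and with spectrum in $(-\eps,\eps)^m$. For $x\in\TT^d$, put
$$
 f_x(y)=\varphi(y)\,f\Big(x+\sum_iy_iv_i\Big),\qquad y\in\RR^m.
$$
By the choice of $\eps$,
$$
 S^1_{\xi^k_1}\cdots S^m_{\xi^k_m}f_x(y)=\varphi(y)\,(S_{R_k}f)\Big(x+\sum_iy_iv_i\Big).
$$
We apply \eqref{euclid} to $f_x$, raise both sides to the power $p$, and integrate over $x\in\TT^d$. Since the measure on $\TT^d$ is translation invariant, we obtain \eqref{main}.\qed

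\end{document}
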